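\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{defn}[equation]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[Planar functions in large characteristic]{Planar functions in odd dimension and large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A function on a finite field is planar if all of its nontrivial difference
maps are bijective. The Dembowski--Ostrom conjecture, which goes back to 1968,
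predicts that in characteristic $p>3$ every planar function is quadratic.
We prove this conjecture over $\F_{p^n}$ for every odd $n$ and every
sufficiently large $p$, with no hypothesis on the degree or the shape of the
function. For every $n$, odd or even, we show that the graph of a planar
function lies on an absolutely irreducible $n$-dimensional variety whose degree
is bounded in terms of $n$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout this paper $p$ is an odd prime and $q=p^n$. One calls
$f\colon\F_q\to\F_q$ \textit{planar}, or \textit{perfect nonlinear}, if
$x\mapsto f(x+a)-f(x)$ permutes $\F_q$ whenever $a\ne0$. Dembowski and Ostrom
\cite{DO} introduced these functions because each of them defines a projective
plane of order $q$ with a collineation group of order $q^2$. We say that $f$ is
\textit{quadratic} if
\[
f(x)=\sum_{i\le j}a_{ij}x^{p^i+p^j}+\sum_i b_ix^{p^i}+c,
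\]
or equivalently if its coordinates over $\F_p$ are polynomials of degree at
most two.

\stepcounter{equation}\stepcounter{equation}
Up to equivalence, two kinds of planar functions are known:
\begin{enumerate}
\item[(1.1)] quadratic ones, which correspond to commutative semifields
\cite{CH}; and
\item[(1.2)] the monomials $x^{(3^i+1)/2}$ with $p=3$ and $\gcd(i,2n)=1$
\cite{CM}.
\end{enumerate}
The Dembowski--Ostrom conjecture says that only the first kind occurs when
$p>3$. It was proved for $n=1$ by Gluck \cite{G}, Hiramine \cite{H}, and
R\'onyai and Sz\H{o}nyi \cite{RS}. We know of no other $n$ for which the
literature settles it for infinitely many $p$. Our main result does so for all
odd $n$.

\begin{thm}\label{main}
For each odd $n$ there is a number $p_0(n)$ such that, if $p>p_0(n)$, then every
planar function on $\F_{p^n}$ is quadratic.
\end{thm}

This determines the associated planes, and it classifies the planar monomials
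over these fields with no restriction on the exponent.

\begin{cor}\label{maincor}
Let $n$ be odd and $p>p_0(n)$. Then
\begin{itemize}
\item the plane of any planar function on $\F_q$ is coordinatized by a
commutative semifield; and
\item for $t>0$, the monomial $x^t$ is planar on $\F_q$ if and only if
$t\equiv p^i+p^j\pmod{q-1}$ for some $i,j\ge0$.
\end{itemize}
\end{cor}

We do not prove the conjecture for even $n$, and our proof gives no value for
$p_0(n)$. However, the first half of the argument works in every dimension.

\begin{thm}\label{variety}
For each $n$ there is a number $d(n)$ such that the graph of any planar function
$\F_p^n\to\F_p^n$ lies on an absolutely irreducible $n$-dimensional subvariety
of $\A^{2n}$, defined over $\F_p$, of degree at most $d(n)$.
\end{thm}

For $n>1$, earlier work on the conjecture has mostly concerned monomials. These
were classified for $n=2,3,4$ in \cite{C,BCV,CL}, and for $n$ a power of two and
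$p>5$ by Beierle and Beyne \cite{BB}. Zieve \cite{Z} classified the planar
monomials $x^t$ with $(t-1)^4\le q$ by means of exceptional polynomials. There
the degree bound is what makes Weil's estimate applicable. An arbitrary function
comes with no such bound, and Theorem~\ref{variety} supplies a substitute.
Its proof starts from the $p$-adic divisibility used in \cite{BB}. The main new
tool is a way of combining this divisibility with a tangent hyperplane so as to
isolate one point of the graph. Once the variety is available, we study its
points over Puiseux series. When $n$ is odd, the quadratic character makes $f$
behave like a convex function, and this forces it to be quadratic.

Section 2 collects background material. Section 3 develops the isolation
method, and Section 4 proves Theorem~\ref{variety}. Section 5 establishes the
convexity property. Theorem~\ref{main} and Corollary~\ref{maincor} are proved in
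Sections 6 and 7.

\section{Background results}

Let $f\colon\F_p^n\to\F_p^n$ be planar, let $D\subset\F_p^{2n}$ be its graph, and
put $N:=0\times\F_p^n$. Every point outside $N$ is a difference of two points of
$D$ in exactly one way, and no nonzero point of $N$ is such a difference. Hence
every point equals $P+Q$ for at most two pairs $(P,Q)\in D^2$.

Write $\psi(y):=e^{2\pi iy/p}$, let $\eta$ be the quadratic character of $\F_p$,
and put $\mathfrak g:=(\sum_y\psi(y^2))^n$. For a linear form $\chi$ on
$\F_p^{2n}$ put $\hat g(\chi):=\sum_Pg(P)\psi(\chi(P))$, and let
$W:=\widehat{1_D}$. The symbol $\E$ denotes an average.

\begin{lemma}\label{fourier}
We have $W=0$ on $N^\perp\setminus\{0\}$. For $\chi\notin N^\perp$ there is
$h(\chi)\in\F_p$ such that
$W(t\chi)=\pm\eta(t)^n\mathfrak g\,\psi(th(\chi))$ for all $t\ne0$, with a sign
independent of $t$. There is a function $\kappa\colon\F_p^{2n}\to\{0,\pm1\}$,
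vanishing exactly on $D$, such that for $r\ne0,1$
\begin{equation}\label{chord}
\#\{(P,Q)\in D^2: rP+(1-r)Q=S\}=1+\eta(r(1-r))^n\kappa(S).
\end{equation}
Moreover $\hat\kappa$ equals $\mathfrak g^2\psi(h)$ off $N^\perp$ and vanishes on
$N^\perp$. No three points of $D$ are collinear.
\end{lemma}

\begin{proof}
Planarity gives the first assertion, and $|W|^2=q$ off $N^\perp$. Since $p$ is
totally ramified in $\mathbb Q(\psi(1))$, the quotient $W(\chi)/\mathfrak g$ is a
unit whose conjugates have absolute value one, hence a root of unity (cf.\
\cite{KSW}). Galois conjugation gives the formula for $W(t\chi)$. The left side
of \eqref{chord} has transform $W(r\chi)W((1-r)\chi)$, so \eqref{chord} holds with
the stated $\hat\kappa$. Taking $r=1/2$ shows that $\kappa$ is an odd integer off
$D$. As $\sum\kappa^2=q^2-q$, it is $\pm1$ off $D$ and $0$ on $D$. The last
assertion is \eqref{chord} for $S\in D$.
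\end{proof}

The next lemma is the divisibility argument of Ax \cite{Ax}, which was applied
to planar functions in \cite{BB}.

\begin{lemma}\label{div}
Let $\tilde P\in\Z_p^{2n}$ be the Teichm\"uller lift of $P$. If $\Theta$ is a
polynomial over $\Z_p$ of degree $k$, then $\sum_{P\in D}\Theta(\tilde P)$ has
$p$-adic valuation at least $n/2-k/(p-1)$.
\end{lemma}

\begin{proof}
For $y\in\F_p$ we have $\sum_{t\ne0}\tilde t^{\,-1}\psi(ty)=\pi\tilde y$, where
$\pi$ is a Gauss sum of valuation $1/(p-1)$ by Stickelberger's theorem. So
$\pi^k\sum_P\Theta(\tilde P)$ is an integral combination of values of $W$, and
these have valuation at least $n/2$.
\end{proof}

We use the following result of Nie and Wang \cite{NW}.

\begin{prop}\label{closure}
Let $Y,Y'\subset\F_p^m$ and $k<p$. If every polynomial of degree at most $k$
which vanishes on $Y$ also vanishes on $Y'$, then
$\binom{k+m}{m}|Y'|\le p^m|Y|$.
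\end{prop}

Both theorems will be proved by contradiction. So fix $n$, a sequence of planar
functions with $p\to\infty$, and a nonprincipal ultrafilter. Assertions about
$\F_p$, and the symbols $o$ and $O$, are understood along this ultrafilter. The
ultraproduct $F$ of the fields $\F_p$ has characteristic zero, and an algebraic
set over $F$ amounts to a sequence of algebraic sets of bounded degree. We view
$D$ as a subset of $F^{2n}$. Counts and averages over $F$-points refer to the
corresponding $\F_p$-points, and ``almost all'' means all but a proportion
$o(1)$. A \textit{variety} is absolutely irreducible, and is defined over $F$
unless we say otherwise. ``Definable'' refers to the language of rings.

\begin{prop}\label{pseudo}
\begin{enumerate}
\item[(a)] A variety of dimension $d$ has $(1+o(1))p^d$ points. A nonempty
definable set whose Zariski closure has dimension $d$ has $(c+o(1))p^d$ points
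for some $c>0$. In a definable family, $(d,c)$ takes finitely many values, each
on a definable set of parameters.
\item[(b)] Off a proper closed subset of a variety, membership in a given
definable set is determined by the Frobenius class in some finite Galois cover.
Each class which acts as Frobenius on the constants occurs for a positive
proportion of points.
\item[(c)] Let $Y$ be a variety, and let $w$ be a real function on $Y(F)^2$ with
finitely many values and definable level sets. There is a finite definable
partition of $Y(F)$ such that $\E\,w(P,P')g(P)g(P')=o(1)$ for every bounded $g$
having mean zero on each part.
\end{enumerate}
\end{prop}

\begin{remark}
Part (a) is the Lang--Weil estimate and its extension in \cite{CDM}. Part (b) is
Galois stratification together with the Chebotarev theorem \cite{FJ}. Part (c)
is Tao's algebraic regularity lemma \cite{T}.
\end{remark}

The last lemma of this section is an iterated Cauchy--Schwarz argument, in the
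spirit of \cite{T}.

\begin{lemma}\label{walk}
Let $y\colon X\to Y$ and $z\colon X\to Z$ be dominant morphisms of varieties,
where $y$ has absolutely irreducible generic fibre. There are a variety $X'$ and
dominant morphisms $y_0,y_1\colon X'\to Y$, with absolutely irreducible generic
fibres, such that:
\begin{enumerate}
\item[(i)] if $g,b$ are bounded real functions and
$\E_{X'}g(y_0)g(y_1)=o(1)$, then $\E_Xg(y)b(z)=o(1)$;
\item[(ii)] let $I\subset Y\times Y$ be the closure of the image of $X'$. If
$(s,s')$ is a general point of $I$, and $v$ is a tangent vector at a general
point of $y^{-1}(s)$ with $dz(v)=0$, then $(dy(v),0)$ is tangent to $I$ at
$(s,s')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace $F(Z)$ by its algebraic closure in $F(X)$, and shrink the varieties so
that $y$ and $z$ are smooth with absolutely irreducible fibres. Then the chain
$X_k:=X\times_ZX\times_YX\times_Z\dots\times_ZX$ with $2k$ factors is a variety.
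Let $I_k$ be the closure of its image in $Y\times Y$ under the two ends.
Repeating the first entry twice more shows that $I_k\subset I_{k+1}$, so
$I_k=I_{k+1}$ for some $k$. Take $X':=X_k$. If $(y(x),s')$ is the image of a
chain and $z(x')=z(x)$, then $(y(x'),s')\in I_{k+1}=I$. Differentiating at $x'=x$
gives (ii). Let $Tg$ be the conditional expectation of $g(y)$ given $z$. By
Lang--Weil, $\E_{X'}g(y_0)g(y_1)=\langle(T^*T)^kg,g\rangle+o(1)$. If this is
$o(1)$ then $\|Tg\|=o(1)$ by the spectral theorem, which gives (i).
\end{proof}

\section{Isolating a point of the graph}

Call a polynomial over $\F_p$ in the coordinates $X_1,\dots,X_{2n}$
\textit{small} if its degree is $o(p)$.

\begin{defn}
A \textit{chart} consists of small polynomials $c,G_1,\dots,G_r$ and a choice
$u_1,\dots,u_j$ of $j=2n-r$ coordinates, with the following properties. The set
$D_c:=\{P\in D:c(P)\ne0\}$ is nonempty, the $G_i$ vanish on $D_c$, and $c$ is
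divisible by the Jacobian $J$ of the $G_i$ with respect to the other $r$
coordinates.
\end{defn}

Given a chart, the set $Z:=\{G_1=\dots=G_r=0,\ c\ne0\}$ is smooth, with \'etale
coordinates $u$. Let $R$ be its coordinate ring. Each $g\in R$ is uniquely
$\sum_\alpha g_\alpha^pu^\alpha$ with $0\le\alpha_i<p$. The Cartier operator
$C(g):=g_{(p-1,\dots,p-1)}$ commutes with Poincar\'e residues, so (as in
\cite{Fe})
\begin{equation}\label{cartier}
C^e(g)=J^{-1}C_0^e\bigl(J\,(G_1\cdots G_r)^{p^e-1}g\bigr)
\end{equation}
for polynomials $g$. Here $C_0$ is the Cartier operator of $\F_p[X]$, which
divides degrees by at least $p$. Call an element of $R$ \textit{moderate} if it
is a polynomial of degree $o(p^2)$ divided by $c^{O(p)}$. By \eqref{cartier},
$C$ maps a moderate element to a small polynomial divided by $c^{O(1)}$.

Lift the $G_i$ to $\Z[X]$ and put $\delta G_i:=(G_i(X^p)-G_i(X)^p)/p$. We assign
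\textit{weight} $1$ to each $X_i$ and weight $p$ to each $\delta G_i$. Write $P$
and $Q$ for the tautological points of the two factors of $R\otimes_{R^p}R$, and
put $\xi:=u(P)-u(Q)$. This ring is $R[\xi]/(\xi_1^p,\dots,\xi_j^p)$.

\begin{lemma}\label{isolate}
Fix $\epsilon>0$. There is no identity
\[
\sum_i\theta_i(P)\,a_i(Q)=a(Q)\,(\xi_1\cdots\xi_j)^{p-1}
\]
in which the $\theta_i$ are polynomials in $X$ and the $\delta G_k$ of weight at
most $(n/2-\epsilon)p$, the $a_i$ are uniformly moderate, and $a$ is nonzero at
some point $P_0\in D_c$.
\end{lemma}

\begin{proof}
Let $g$ be the polynomial of degree $2n(p-1)$ which represents the indicator
function of $P_0$. Apply the map $s\otimes t\mapsto s\,C(tg)^p$ to the identity.
Since $(\xi_1\cdots\xi_j)^{p-1}=\sum_\alpha u^\alpha\otimes u^{p-1-\alpha}$, we
obtain $\sum_i\theta_iC(a_ig)^p=ag$. Taking $p$-th powers has no effect on values
at $\F_p$-points. Hence $c^mag=\sum_i\theta_is_i$ on $D_c$, with $m$ bounded and
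the $s_i$ small.

For $P\in D_c$ we have $\delta G_k(P)\equiv G_k(\tilde P)/p\pmod p$. Consider a
monomial $X^\beta\delta G_{k_1}\cdots\delta G_{k_e}$ of $\theta_i$. By
Lemma~\ref{div}, the sum over $D$ of a lift of
$c^ns_iX^\beta G_{k_1}\cdots G_{k_e}$ has valuation at least $e+\epsilon-o(1)$,
hence at least $e+1$. The points outside $D_c$ contribute multiples of $p^n$, and
$n\ge e+1$. Dividing by $p^e$, we find that $\sum_{D_c}c^n\theta_is_i=0$ in
$\F_p$. Thus $c(P_0)^{m+n}a(P_0)=0$, a contradiction.
\end{proof}

\begin{prop}\label{piece}
If a polynomial $c_0$ over $F$ does not vanish identically on $D$, then some
$n$-dimensional variety, not contained in $\{c_0=0\}$, contains a positive
proportion of $D$.
\end{prop}

\begin{proof}
Choose a chart with $c_0\mid c$ and $r$ maximal. Let $Z'$ be the union of the
components of $Z$ which meet $D_c$. These components have smooth rational
points, so they are absolutely irreducible.

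\textit{Step 1: a small polynomial $\phi$ which vanishes on $D_c$ vanishes on
$Z'$.} Suppose not. We lower the order of vanishing by taking Frobenius roots, as
in \cite{BMS}. Choose $p^e$ larger than all the finite orders of $\phi|_Z$ at
points of $D_c$. Let $\nu\le jp^e$ be least such that $\phi^\nu$ lies in the
Frobenius power $\mathfrak m_P^{[p^e]}$ for every $P\in D_c$. Then $\nu\ge2$,
and at some $P\in D_c$ we have $\ord_P\phi^{\nu-1}<jp^e$, whence
$\ord_P\phi^\nu<(j+1)p^e$. Write $\phi^\nu=\sum\phi_\alpha^{p^e}u^\alpha$ with
$0\le\alpha_i<p^e$. Every $\phi_\alpha$ vanishes on $D_c$, and one of them has
order at most $j$ at $P$. By \eqref{cartier}, each $J\phi_\alpha$ is small. If a
small polynomial has order at least two at every point of $D_c$, then its images
under $J\,\partial/\partial u_i$ are small and vanish on $D_c$. So after fewer
than $j$ differentiations we reach a small polynomial which vanishes on $D_c$ and
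has order one at some point of $D_c$. It can serve as $G_{r+1}$, contrary to
maximality.

It follows that, for some fixed $\epsilon>0$, every polynomial of degree at most
$\epsilon p$ which vanishes on $D_c$ vanishes on $Z'$. By
Proposition~\ref{closure},
\begin{equation}\label{dense}
|Z'(\F_p)|=O(|D_c|).
\end{equation}
All this remains true if we multiply $c$ by a small polynomial which does not
vanish identically on $D_c$.

\textit{Step 2: some linear form $y$ has nonsingular Hessian, with respect to
$u$, at some point of $D_c$.} Choose $y$ and the point so that the rank $\rho$ of
$\Hess y$ is maximal, and suppose $\rho<j$. After enlarging $c$ we may write
$u=(u',u'')$ so that the $\rho\times\rho$ block belonging to $u'$ is invertible
on $Z$. By Step 1, the Hessian of each linear form has rank at most $\rho$ on
$Z'$, where we now work. Put $b':=\partial y/\partial u'$ and
$b'':=\partial y/\partial u''$. Then $(b',u'')$ are \'etale coordinates. Let
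$\partial$ be differentiation with respect to the last of them. It kills $b''$,
since $\Hess y$ has rank $\rho$. So it kills $y^*:=y-b'\cdot u'-b''\cdot u''$,
whose differential is $-u'\cdot db'-u''\cdot db''$. From
\[
u'=-\partial y^*/\partial b'-u''\cdot\partial b''/\partial b'
\]
we get $\partial^2u=0$. As $\Hess(y+sX_i)$ has rank at most $\rho$ for all $s$,
the form $\Hess X_i$ vanishes on the null vector $\partial$ of $\Hess y$. Hence
$\partial^2X=0$.

Thus $\partial^k\phi(P)$ is the $k$-th derivative of the polynomial $\phi$ along
the line $\ell_P$ through $P$ with direction $v:=\partial X(P)$. In particular,
a small polynomial $\phi$ with $\partial^k\phi(P)=0$ for all $k\ge0$ vanishes on
$\ell_P$. Apply this to the $G_i$ and to the numerators of $\partial X-v$. We
find that $\ell_P\cap\{c\ne0\}$ lies in $Z'$, and that $\partial X$ is constant
on it. So distinct lines $\ell_P$ with $P\in D_c$ are disjoint in $Z'$. Each has
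$p-o(p)$ rational points in $Z'$ and at most two points in $D$. This contradicts
\eqref{dense}.

\textit{Step 3: $j\ge n$.} The lifted equations define a smooth lift $\tilde R$
of $R$ over $\Z/p^2$. The point $Q$ lifts to the tautological point, and $P$
lifts to the point $Q+\Delta$ over $\tilde R[\xi]/(\xi_1^p,\dots,\xi_j^p)$ with
$u(P)=u(Q)+\xi$ and $\Delta\equiv0\pmod\xi$. For $z$ in the ideal $(\xi)$ of this
ring, $z^p$ is divisible by $p$; put $\gamma(z):=z^p/p\in R\otimes_{R^p}R$. Let
$\Omega(z_1,z_2,\dots)$ be the integer polynomial $((\sum z_i)^p-\sum z_i^p)/p$.
Since $G_k(P)=G_k(Q)=0$ and
$P_i^p=Q_i^p+p\,\Omega(Q_i,\Delta_i)+p\,\gamma(\Delta_i)$, we have
\[
\delta G_k(P)-\delta G_k(Q)=\sum_i\frac{\partial G_k}{\partial X_i}(Q)^p
\bigl(\Omega(Q_i,\Delta_i)+\gamma(\Delta_i)\bigr).
\]
Put $w:=y(P)-y(Q)-\sum_i\frac{\partial y}{\partial u_i}(Q)\,\xi_i$. Then
$w=\sum\chi_i\Delta_i$, where $\chi=\sum b_k\,dG_k(Q)$ is a conormal vector and
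each $Jb_k$ is small. Therefore
\[
\gamma(w)=\sum_kb_k^p\bigl(\delta G_k(P)-\delta G_k(Q)\bigr)
-\sum_i\chi_i^p\,\Omega(Q_i,\Delta_i)
+\Omega(\chi_1\Delta_1,\dots,\chi_{2n}\Delta_{2n}).
\]
So $\gamma(w)$ has weight at most $p$ in $P$, with moderate coefficients in $Q$.

Write $m:=j(p-1)/2=ep+s$ with $0\le s<p$. Then $w^s\gamma(w)^e$ has weight at
most $m$. It lies in $(\xi)^{j(p-1)}$, the last nonzero power of $(\xi)$, and it
depends only on the quadratic part of $w$. Locally on $Z$ that part is
$\sum_{i=1}^jz_i$, where $z_i=a_i\ell_i(\xi)^2$ with $\ell_i$ linear. Then
$w^s\gamma(w)^e=(\sum z_i)^s\Omega(z)^e$. As $z_i^{(p+1)/2}=0$ modulo $p$, only
the monomial $\prod z_i^{(p-1)/2}$ survives. Its coefficient is
$m!/\bigl(p^e(\frac{p-1}2)!^{\,j}\bigr)$, which is a $p$-adic unit. Hence
$w^s\gamma(w)^e$ is a nonzero constant times
\[
(\det\Hess y)(Q)^{(p-1)/2}\,(\xi_1\cdots\xi_j)^{p-1}.
\]
By Lemma~\ref{isolate} we must have $j\ge n$.

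Finally, let $d$ be the degree of the closure of $Z'$. Generic projection to a
hypersurface shows that the polynomials of degree at most $\epsilon p$ span a
space of functions on $Z'$ of dimension at least a positive constant times
$\min(d,p)\,p^j$. By Step 1 this dimension is at most $|D_c|\le p^n$. So $j=n$,
$d$ is bounded, and $D_c$ is a positive proportion of $D$. The closure of one of
the components of $Z'$ is the required variety.
\end{proof}

\begin{remark}
The use of tangent hyperplanes to constrain rational points goes back to
St\"ohr and Voloch \cite{SV}. Polynomials like $\delta G_i$ occur in the
Fedder-type criteria of \cite{KTY}.
\end{remark}

\section{Proof of Theorem~\ref{variety}}

For bounded $p$ the theorem is trivial, since we may use the graph of a
polynomial map representing $f$. So it suffices to show that $D$ lies on an
$n$-dimensional variety. Let $V$ be any $n$-dimensional variety with
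$|D\cap V|=(\delta+o(1))q$ and $\delta>0$. We will show that $V$ is determined by
the function $h$ of Lemma~\ref{fourier}.

For a real function $g$ on $\F_p^{2n}$ with $\sum g^2=O(q)$, put
$\mu(g):=q^{-1}\sum g$ and
\[
\lambda_g(\chi):=q^{-1}\,\E_{t\ne0}\,\hat g(t\chi)\overline{W(t\chi)}
\quad(\chi\ne0),\qquad\lambda_g(0):=0 .
\]
This function is real, and $\E\lambda_g^2\le\mu(g^2)$. Since
$\eta(r(1-r))^n\hat\kappa(\chi)=W(r\chi)W((1-r)\chi)$ for $\chi\ne0$, Parseval's
identity gives
\begin{equation}\label{form}
\E\lambda_g^2=q^{-2}\sum_{P,Q}g(P)g(Q)\,
\E_{r\ne0,1}\,\eta(r(1-r))^n\kappa(rP+(1-r)Q)+o(1).
\end{equation}
(On rescaling $\chi$, the pair $(r,1-r)$ runs through all pairs of nonzero
scalars except those with sum zero.) If $g$ is bounded and supported on $D$,
then by \eqref{chord} the right side is $\mu(g)^2+o(1)$. Also
$\E\lambda_g=\mu(g)+o(1)$ by Parseval. So for such $g$
\begin{equation}\label{const}
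\E\bigl(\lambda_g-\mu(g)\bigr)^2=o(1).
\end{equation}

The difference map $V\times V\to\A^{2n}$ is dominant, by counting. So for general
$P,Q\in V$ we can write $P-Q=\alpha+\beta$ uniquely with $\alpha\in T_PV$ and
$\beta\in T_QV$. The fibres of $(P,Q,r)\mapsto rP+(1-r)Q$ have the tangent vector
\begin{equation}\label{tangent}
\bigl(-\alpha/r,\ -\beta/(1-r),\ 1\bigr).
\end{equation}

\begin{lemma}\label{integral}
If $\phi\in F(V)$ and $d\phi_P(\alpha)=0$ for general $P,Q$, then $\phi$ is
constant.
\end{lemma}

\begin{proof}
Suppose not. Choose independent random signs $b(s)$ for $s\in\F_p$, and let
$g:=b(\phi)$ at the points of $D\cap V$ where $\phi$ is defined, and $g:=0$
elsewhere. The expected value of $\mu(g)^2$ is $o(1)$. Put
\[
B(S):=\E_{r\ne0,1}\,\eta(r(1-r))^n\sum_{Q\in D,\ rP+(1-r)Q=S}g(P).
\]
For $\chi\ne0$ we have
$\hat B(\chi)=\hat\kappa(\chi)\,q^{-1}\E_{r\ne0,1}\,\hat g(r\chi)\overline{W(r\chi)}$.
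So \eqref{const} gives $\E_SB^2\le2\mu(g)^2+o(1)$.

On the other hand, for $S\notin D$ the sign $\eta(r(1-r))^n$ is the same in all
terms of $B(S)$, by \eqref{chord}. Thus $B(S)=\pm\sum_sb(s)m_s(S)$ with
$m_s(S)\ge0$ and $\E_S\sum_sm_s=\delta+o(1)$, and the expected value of $B(S)^2$
is $\sum_sm_s(S)^2$. The terms with $Q\in V$ contribute $\delta^2+o(1)$ to
$\E_S\sum_sm_s$. By \eqref{tangent}, $\phi(P)$ is an algebraic function of $S$ on
$V\times V\times\A^1$. So, apart from a negligible set, these terms involve only
$O(1)$ values of $s$ for each $S$. By Cauchy--Schwarz, $\E_S\sum_sm_s^2$ is
bounded away from zero, a contradiction.
\end{proof}

\begin{lemma}\label{definable}
There is a bounded function $\theta$ on $V(F)$, constant on the parts of a finite
definable partition, such that $\E(\lambda_\theta-\delta)^2=o(1)$.
\end{lemma}

\begin{proof}
For $c\in F^*$ substitute $r=1/(1+cs^2)$, so that $\eta(r(1-r))=\eta(c)$. We
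treat the two square classes of $c$ separately. Apply Lemma~\ref{walk} to the
maps sending $(P,Q,s)$ to $(P,Q)$ and to $rP+(1-r)Q$. We obtain a variety $X'$
with a map $(P_0,Q_0,P_1,Q_1)$ to $V^4$. By (ii) and \eqref{tangent}, used for
two values of $r$, the vector $(\alpha(P_0,Q_0),0,0,0)$ is tangent to the image.
It lifts to $X'$ by generic smoothness.

Now apply Lemma~\ref{walk} to the maps $P_0$ and $(Q_0,P_1,Q_1)$ on $X'$. We
obtain a variety $X''$ dominating some $I\subset V\times V$, and
$(\alpha(P,Q),0)$ is tangent to $I$ at a general point $(P,P')$ for general $Q$.
So the derivation $\alpha$ preserves the ideal of the generic fibre of $I$ over
the first factor. It therefore kills the coefficients, in $F(V)$, of a reduced
Gr\"obner basis of that ideal. By Lemma~\ref{integral} these are constants, so
$I=V\times V$.

By Proposition~\ref{pseudo}(a), the image of the uniform measure on $X''$ has,
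up to $o(1)$, a density $w$ to which Proposition~\ref{pseudo}(c) applies. Take a
partition which works for both classes of $c$. If a bounded $g$ has mean zero on
each part, then two applications of (i) and \eqref{form} give
$\E\lambda_g^2=o(1)$. Let $\theta$ be the conditional expectation of
$1_{D\cap V}$ on this partition, and use \eqref{const}.
\end{proof}

For $y\in\F_p$ put
\[
T(\chi,y):=q^{-1/2}\sum_P\theta(P)\,\E_{t\ne0}\,\eta(t)^n\psi\bigl(t(\chi(P)-y)\bigr).
\]
Then $\E_{\chi,y}|T|^2=O(1/p)$ by Parseval, while
$|T(\chi,h(\chi))|=|\lambda_\theta(\chi)|>\delta/2$ for almost all $\chi$. By
Proposition~\ref{pseudo}(b) we may assume that $\theta$ is a class function for a
finite \'etale cover of a smooth open subset of $V$, extended by zero. Choose a
Whitney stratification of the projective closure of $V$ which is compatible with
this open set and with the hyperplane at infinity. Let $U$ be the open set of
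pairs $(\chi,y)$ for which the hyperplane $\chi=y$ is transverse to all strata.

We claim that $T=O(p^{-1/2})$ on $U$. The inner average in $T$ is a multiple of
$\eta(\chi(P)-y)$ if $n$ is odd, and a combination of $1$ and the indicator of
$\chi(P)=y$ if $n$ is even. So by the trace formula, $T$ is a linear combination
of trace functions of direct image sheaves which come from characteristic zero.
They are lisse on $U$, by Thom's isotopy lemma and spreading out. Decompose them
to write $T=\sum c_it_i$ on $U$, where the $t_i$ are the trace functions of
boundedly many geometrically irreducible, geometrically distinct sheaves of
weight zero and bounded rank. Deligne's theorem \cite{De}, with the uniformity
provided by \cite{SFFK}, gives $\E_U|T|^2=(1+o(1))\sum|c_i|^2$. The claim
follows.

Hence, for almost all $\chi$, the hyperplane $\chi=h(\chi)$ lies on the dual
$Z^\vee$ of the closure of some stratum $Z$. Strata at infinity account for only
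$O(p^{2n-1})$ forms $\chi$. So do those components of the $Z^\vee$ which are not
absolutely irreducible hypersurfaces. In the remaining cases, biduality shows
that almost all rational points of $Z^\vee$ are tangent to $Z$ at a rational point
$R$. Suppose that $d:=\dim Z<n$, and let $M$ be the conormal space at $R$. Then
\[
\Bigl|\sum_{\chi\in M\setminus N^\perp}\psi(h(\chi)-\chi(R))\Bigr|
=\frac{|M|}q\Bigl|\sum_{S\in R+M^\perp}\kappa(S)\Bigr|\le\frac{|M|}p .
\]
Since $h(t\chi)=th(\chi)$, only $O(|M|/p)$ forms $\chi\in M$ satisfy
$h(\chi)=\chi(R)$. Summing over the $O(p^d)$ points $R$ again gives
$O(p^{2n-1})$ forms.

Therefore almost all of the hyperplanes $\chi=h(\chi)$ lie on $V^\vee$. This
determines the variety $V^\vee$, and hence $V$. So $V$ is the only
$n$-dimensional variety containing a positive proportion of $D$. By
Proposition~\ref{piece} such a $V$ exists, and every polynomial which vanishes on
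$V$ vanishes on $D$. Thus $D\subset V$, and the theorem is proved.

\section{Limits of points on the variety}

Since $|D|=q$, almost all points of $V(F)$ lie in $D$. In this section we
determine the remaining points of $D$, and then the behaviour of $V$ at infinity.

Let $F_0$ be a countable elementary subfield of $F$ over which $V$ is defined.
Unless we say otherwise, \textit{generic} means generic over $F_0$. A definable
set of positive density contains generic points, and a set which is definable
over $F_0$ and contains a generic point has positive density. Let
$K:=\bigcup_mF((\tau^{1/m}))$, with its valuation $v$. A vector over $K$ is
\textit{bounded} if it has nonnegative valuation, and then it \textit{reduces}
to a vector over $F$. Any smooth $K$-point of a variety can be made generic, over
any countable field, by a perturbation of arbitrarily high order. The fields
$F_0$, $F$ and $K$ have the same absolute Galois group $\hat\Z$, generated by
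the Frobenius $\sigma$ of $F$. The quadratic character $\eta$ of an element of
$K^*$ is that of its leading coefficient.

Let $Y\to\A^d$ be a generically finite dominant map over $F_0$. Let $\mathcal L$
be the compositum of $\bar F_0$ and the Galois closure of $F_0(Y)/F_0(\A^d)$. By
a \textit{sheet} we mean a point of $Y(\mathcal L)$ above the generic point of
$\A^d$. By a \textit{Frobenius} we mean one of the finitely many automorphisms of
$\mathcal L/F_0(\A^d)$ which induce $\sigma$ on $\bar F_0$. A generic point of
$K^d$ gives a valuation $\nu$ on $\mathcal L$ and a Frobenius preserving $\nu$,
and its preimages in $Y(K)$ are the sheets fixed by that Frobenius. So by the
Chebotarev theorem, a relation among rational preimages which holds for almost all
points of $F^d$ holds for every generic point of $K^d$. In particular:
\begin{itemize}
\item a generic $x\in K^n$ lies below exactly one point $(x,f(x))$ of $V(K)$;
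\item a generic $S\in K^{2n}$ equals $P-Q$ for exactly one pair in $V(K)^2$;
\item if we define $\kappa$ at generic points of $K^{2n}$ by \eqref{chord}, with
$r=1/2$ and $V(K)$ in place of $D$, then this version of \eqref{chord} holds for
all generic $(S,r)$.
\end{itemize}

We will use two facts about real valuations $\nu$ on $\mathcal L$ which are
trivial on $\bar F_0$ and preserved by some Frobenius. First, the Frobenii
preserving $\nu$ form a coset of the geometric decomposition group. On each orbit
of that group which is stable under the coset, they have one fixed sheet on
average. (This is the standard counting lemma for exceptional covers; see
\cite{GTZ}.) Second, if the restrictions of a sequence $\nu_i$ to
$\bar F_0(\A^d)$ converge pointwise, then a subsequence of the $\nu_i$ converges,
since the values $\nu_i(a)$ are bounded in terms of the minimal polynomial of
$a$. Together these facts give the following.

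\begin{lemma}\label{unique}
Suppose that every Frobenius fixes exactly one sheet. Then the valuation induced
on $F_0(Y)$ by $\nu$ and the fixed sheet depends only on the restriction of $\nu$
to $\bar F_0(\A^d)$, and does so continuously.
\end{lemma}

Call a point of $V(F)$ \textit{central} if it is the reduction of a smooth point
of $V(K)$. Equivalently, it is the image of an $F$-point of a resolution of
singularities. So the central points form a definable set, which includes all
smooth points.

\begin{lemma}\label{open}
Let $\pi(P,Q)$ be either $P-Q$ or $(P+Q)/2$, and let $a$ be a pair of distinct
central points. Suppose that the fibre of $\pi|_{V\times V}$ contains no
positive-dimensional variety through $a$ in which central pairs are Zariski dense.
Then every generic point of $K^{2n}$ reducing to $\pi(a)$ has a preimage in
$V(K)^2$ reducing to $a$.
\end{lemma}

\begin{proof}
After enlarging $F_0$ and perturbing the given point, we may assume that $a$ is
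defined over $F_0$. A Frobenius fixes either one sheet, or none, or two which are
exchanged by $(P,Q)\mapsto(Q,P)$. So for any $\nu$ it fixes at most one sheet
reducing to $a$. By the counting lemma, if one Frobenius preserving $\nu$ fixes
such a sheet then they all do. In that case call the restriction of $\nu$ to
$\bar F_0(\A^{2n})$ \textit{good}.

Let $S$ be a generic point reducing to $\pi(a)$. For
$v(S-\pi(a))\le t\le\infty$ and a polynomial $g$, let $v_t(g)$ be the least
valuation of a coefficient of $g(S+\tau^tX)$. This is a continuous path of
$\sigma$-invariant valuations. It joins a multiple of $\ord_{\pi(a)}$ to the
valuation defined by $S$. We claim that goodness is constant along it.

Let $t_i\to t$. Passing to a subsequence, we may take extensions $\nu_i\to\nu$
of $v_{t_i}\to v_t$ which are all preserved by one Frobenius. If $v_t$ is good,
then a fixed sheet reduces to $a$ under $\nu$, hence under $\nu_i$ for large $i$.
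Conversely, suppose that a fixed sheet reduces to $a$ under every $\nu_i$. Its
centre under $\nu$ is then a variety in the fibre. This centre contains $a$,
because a polynomial which is nonzero at $a$ has valuation zero throughout.
Central pairs are dense in it, since it is dominated by the centre on a
resolution. So the centre is $a$, and $v_t$ is good. This proves the claim.

As $a$ is central, some $S$ defines a good valuation. So $\ord_{\pi(a)}$ is good,
and therefore every $S$ defines a good valuation.
\end{proof}

\begin{lemma}\label{slide}
Let $Q=z\tau^{-k}+\cdots$ be a generic point of $V(K)$, with $k>0$ and $z\ne0$.
Let $\Lambda$ be the space of vectors $\partial z+cz$, where $c\in F$ and
$\partial$ is a derivation of $F/F_0$. Each element of $\Lambda$ is the reduction
of $Q'-Q$ for some generic $Q'\in V(K)$.
\end{lemma}

\begin{proof}
Apply the automorphism $\exp\bigl(\tau^k(\partial-\frac ck\,\tau\frac d{d\tau})\bigr)$
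of $K/F_0$ to $Q$.
\end{proof}

Note that $\Lambda$ is the tangent space at $z$ to the cone over the $F_0$-locus
of $z$.

\begin{prop}\label{central}
The set $D$ consists exactly of the central points. The leading coefficient of
every unbounded generic point of $V(K)$ lies in $N$.
\end{prop}

\begin{proof}
Let $A$ be the set of noncentral points of $D$, so that $|A|=O(p^{n-1})$. Put
$M:=(A-D)\cup(D-A)$. If $R\notin D$, then
\begin{equation}\label{three}
\#\{P\in D:R-P\in M\}\le3|A|,
\end{equation}
since for each point of $A$ the condition prescribes a nonzero difference or a
sum of two points of $D$.

Let $R$ be central. Consider the Zariski closure of the set of
$(P,P')\in V(F)^2$ with $R+P'-P\in V$. A component containing the diagonal
dominates both factors, so almost all of its points lie in $D^2$. Distinct
off-diagonal points of $D^2$ have distinct differences, and here these lie in
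$V(F)-R$. So the component is the diagonal. Hence Lemma~\ref{open} applies to
the difference map at $(R,P)$ for almost all $P\in D$. For such $P$, uniqueness
of generic differences shows that $(R,P)$ is the only central pair with
difference $R-P$. If $R\notin D$, this forces $R-P\in M$, contrary to
\eqref{three}. So all central points lie in $D$.

Now Lemma~\ref{open} applies to every pair of distinct central points. Thus, if
$P,Q\in V(K)$ are smooth and $P-Q$ reduces to $S\notin N$, then
\begin{equation}\label{dich}
\text{$P$ and $Q$ are unbounded if and only if $S\in M$.}
\end{equation}
If $A$ is empty, the second assertion follows from \eqref{dich} and
Lemma~\ref{slide}. So suppose that $A$ is nonempty.

The set $M\setminus N$ consists of the points outside $N$ which are not
differences of central points, so it is definable over $F_0$. By \eqref{three},
so is $A$. Let $Z$ be a component of the closure of $A$ of largest dimension $d$,
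and let $B$ be the closure of $Z-V$. Counting shows that $B$ has dimension
$n+d<2n$, that it is a component of the closure of $M\cup N$, and that $M$
contains a generic point of $B$. If $S\in B(F)$ is generic and $X\in F^{2n}$ is
generic over $F_0(S)$, then $S+\tau X$ defines the valuation $\ord_B$. So by
Lemma~\ref{unique} and \eqref{dich}, every generic point of $B(F)$ lies in $M$.

Fix such a point $S$, write $S+\tau X=P-Q$, and let $z$ and $\Lambda$ be attached
to $Q$ as in Lemma~\ref{slide}. By \eqref{dich} we have
$S+\Lambda\subset M\cup N$, so $\Lambda\subset T_SB$. Let $\chi$ be a conormal
vector to $B$ at $S$, rational over $F$ and generic over $F_0(S)$. For every
derivation $\partial$ of $F/F_0$ we have $\chi(z)=\chi(\partial z)=0$, whence
$(\partial\chi)(z)=0$. So the common kernel $L$ of the forms $\partial\chi$ has
dimension $e\ge1$.

Suppose that a point $R$ satisfies $\chi(\partial R)=0$ for all $\partial$. Then
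$(\partial\chi)(\partial'R)=(\partial'\chi)(\partial R)$, so $\partial'R\in L$
whenever $\partial'\chi=0$. Hence the coset $R+L$ is algebraic over $F_0(\chi)$.
This applies to $S$. As $(S,\chi)$ has transcendence degree $2n$ and $\chi$ has
transcendence degree $2n-e$, the point $S$ is generic in $S+L$ over the
algebraic closure of $F_0(\chi)$. Let $S'$ be any $F$-point of $S+L$ which is
generic in this sense. Then $(S',\chi)$ is again generic in the conormal variety
of $B$, so $S'\in M$. Write $S'=R_1-R_2$ with $R_i\in D$. Since $S'$ has
transcendence degree $n+d$, the points $R_1,R_2$ are independent; one is generic
in $V$, and the other lies in $A$ and is generic in a $d$-dimensional component
of its closure. It follows that $\chi(\partial R_i)=0$ for all $\partial$. There
are only finitely many possibilities for the $F_0$-locus of $(R_1,R_2,\chi)$. So
$R_1$ and $R_2$ lie in a fixed finite set $\mathcal Y$ of cosets of $L$.

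For $y\in\mathcal Y$ let $a_y$ and $b_y$ be the numbers of points of $A$ and of
$D\setminus A$ in $y$, and let these be zero for other cosets. We have shown that
\[
(1-o(1))\,p^e\le\sum_y(a_{y+S}b_y+b_{y+S}a_y),
\]
while uniqueness of differences gives $\sum_y(a_y+b_y)^2\le(1+o(1))p^e$. If
$S\in L$, the displayed sum is at most $\frac12\sum(a_y+b_y)^2$. If $S\notin L$,
it is at most $(1-c)\sum(a_y+b_y)^2$ with $c>0$ depending only on
$|\mathcal Y|$, because translation by $S$ has no finite orbits. Both cases are
absurd, so $A$ is empty.
\end{proof}

In particular $\kappa$ is definable over $F_0$, and its two definitions agree at
generic points of $F^{2n}$. \textit{From now on $n$ is odd.}

\begin{prop}\label{sign}
There is a function $e\colon F^n\setminus\{0\}\to\{\pm1\}$, satisfying
$e(cw)=\eta(c)e(w)$, with the following property. If we extend $e$ to
$K^n\setminus\{0\}$ by taking leading coefficients, then
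$\kappa(x,f(x)+w)=e(w)$ for every generic $(x,w)\in K^{2n}$.
\end{prop}

\begin{proof}
Let $S\in F^{2n}$ be generic with $\kappa(S)=1$. Then $S=\tau P+(1-\tau)Q$ for
some generic $P,Q\in V(K)$. Suppose that $Q$ is unbounded, and let
$\Lambda=T_z\Gamma$ be as in Lemma~\ref{slide}, where $\Gamma$ is a cone over
$F_0$ of dimension $m\ge1$. Replacing $Q$ by $Q'$ shows that $\kappa=1$ at all
points of $S+\Lambda$ which are generic in $\A^{2n}$, hence at almost all points
of $S+\Lambda$. Since $S$ is generic, a positive proportion of $F^{2n}$ is
therefore covered by cosets of tangent spaces of $\Gamma$ on which $\kappa$ has
mean at least $1/2$. But $|\hat\kappa|\le q$, so by Parseval such cosets of one
space contain at most $4q^2p^{-m}$ points, and $\Gamma$ has only $O(p^{m-1})$
tangent spaces. This is a contradiction.

So $Q$ is bounded. By Proposition~\ref{central}, $\tau P$ reduces to a vector
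$(0,w)$, and $S=(x,f(x)+w)$. Let $x'\in F^n$ and $c\in F^*$ be such that
$(x',cw)$ is generic. The point $c\tau P+(1-c\tau)(x',f(x'))$ reduces to
$(x',f(x')+cw)$, so $\kappa(x',f(x')+cw)=\eta(c)$. Taking $c=1$ shows that
$e_0(w):=\kappa(x,f(x)+w)$ is generically independent of $x$. As $\kappa$ has
mean zero, we also get $e_0(cw)=\eta(c)e_0(w)$ almost everywhere. Both
statements then hold for generic arguments in $K$.

Fix a generic $Q\in V(F)$, and put $e(w):=\kappa(Q+(0,w))$ for
$w\in F^n\setminus\{0\}$. Since $\hat\kappa$ vanishes on $N^\perp$, the set
$\mathcal S:=\{e=1\}$ has exactly $(q-1)/2$ elements. For $w\in\mathcal S$ the
point $Q+(0,w)$ is the midpoint of two distinct points of $D$. So by
Lemma~\ref{open}, $e_0=1$ at every generic point of $K^n$ reducing to $w$. Hence
$e_0=-1$ at every generic point reducing to $cw$, if $c$ is a nonsquare. Thus
$\mathcal S$ and $c\mathcal S$ are disjoint, so they partition
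$F^n\setminus\{0\}$. The proposition follows on rescaling $w$ by a generic scalar
with leading coefficient $1$.
\end{proof}

Combining this with \eqref{chord} gives the convexity property. Let
$\lambda_1,\lambda_2,\lambda_3\in K$ be distinct, let $x,\xi\in K^n$, and suppose
that each point $x+\lambda_i\xi$ is generic. Put $\phi(\lambda):=f(x+\lambda\xi)$.
Then the second divided difference satisfies
\begin{equation}\label{convex}
e\bigl(\phi[\lambda_1,\lambda_2,\lambda_3]\bigr)=1
\quad\text{whenever it is nonzero.}
\end{equation}
Indeed, after a perturbation we may assume that all the data are jointly generic.
If $\lambda_3=r\lambda_1+(1-r)\lambda_2$, then
\[
r\phi(\lambda_1)+(1-r)\phi(\lambda_2)-\phi(\lambda_3)
=r(1-r)(\lambda_1-\lambda_2)^2\phi[\lambda_1,\lambda_2,\lambda_3],
\]
and $e$ takes the value $\eta(r(1-r))$ on the left side.

\section{Proof of Theorem~\ref{main}}

We must show that $V$ is the graph of a quadratic map. Where $x$ is an \'etale
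coordinate on $V$, let $H_x:=\frac12f''(x)$. This is a symmetric bilinear map
with values in $n$-space. Put $\Delta_x(a):=\det(a\cdot H_x)$, a form of degree
$n$ in $n$ variables.

\begin{lemma}\label{lines}
Let $x\in F^n$ be generic and let $u\in F^n$ be nonzero. Then $H_x(u,u)\ne0$. If
$x$ is generic over $F_0(u)$, then $f(x+u/\tau)$ has valuation $-2$.
\end{lemma}

\begin{proof}
The power series $\phi(\lambda):=f(x+\lambda u)$ is not affine, since $D$ contains
all smooth points of $V$ and has no three collinear points. Let $w\lambda^k$ be
its first nonlinear term. For general $b\in F$ the leading coefficient of
$\phi[0,\tau,b\tau]$ is $w(b^{k-1}-1)/(b-1)$. By \eqref{convex} this rational
function of $b$ has constant quadratic character, so it is a constant times a
square. Hence $k=2$.

Next write $f(x+u/\tau)=w\tau^{-k/m}+\cdots$ in $F((\tau^{1/m}))^n$. Here $k>m$ by
Proposition~\ref{central}. Substituting $\tau^{1/m}/b$ for $\tau^{1/m}$ shows that
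$\phi[0,1/\tau,b^m/\tau]$ has leading coefficient $w(b^{k-m}-1)/(b^m-1)$. As
before, $k=2m$.
\end{proof}

\begin{lemma}\label{semifield}
There is a squarefree form $\Delta$ over $F_0$, with no nontrivial zero in $F^n$,
such that $\Delta_x$ is a nonzero multiple of $\Delta$ for all generic $x$.
\end{lemma}

\begin{proof}
Let $x\in F^n$ be generic and $w\in\mathcal S$. We claim that $w=H_x(u,u)$ for
some $u\in F^n$. Choose $r\in F$ generic over $F_0(x)$ such that $\eta(-rt)=-1$,
where $t:=1-r$. Let $w'\in K^n$ reduce to $w$ and be generic over
$F_0(x,r,\tau)$. By Proposition~\ref{sign} and \eqref{chord}, the point
$(x,f(x)+rt\tau^2w')$ equals $rP+tQ$ for generic points $P,Q$ lying above
$x+t\xi$ and $x-r\xi$, for some $\xi\in K^n$. With
$s(\lambda):=(f(x+\lambda\xi)-f(x))/\lambda$, this says that
\[
s(t)-s(-r)=\tau^2w'.
\]
If $v(\xi)>0$, then Taylor expansion and Lemma~\ref{lines} give $w=H_x(u,u)$,
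where $u$ is the leading coefficient of $\xi$. Suppose that $v(\xi)\le0$, and put
$\lambda:=c\tau^{1-v(\xi)}$ with $c\in F^*$. Then
$s(\lambda)=f'(x)\xi+\lambda H_x(\xi,\xi)+\cdots$, and the second term has
valuation $1+v(\xi)$. So for all but one $c$ we have $v(s(\lambda)-s(t))\le1$.
Then $s(\lambda)-s(t)$ and $s(\lambda)-s(-r)$ have the same leading coefficient.
By \eqref{convex} this gives $\eta(\lambda-t)=\eta(\lambda+r)$, that is,
$\eta(-rt)=1$. This contradiction proves the claim.

Since $|\mathcal S|=(q-1)/2$, the map $\pm u\mapsto H_x(u,u)$ is a bijection from
the pairs of nonzero vectors onto $\mathcal S$. If $H_x(u,u')=0$, then $u+u'$ and
$u-u'$ have the same image, so $u=0$ or $u'=0$. Hence $\Delta_x$ has no
nontrivial zero in $F^n$. The Chevalley--Warning theorem, applied to its radical,
shows that it is squarefree. For $a\ne0$ we have
\[
\eta(\Delta_x(a))\,\mathfrak g=\sum_u\psi(a\cdot H_x(u,u))
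=1+2\sum_{w\in\mathcal S}\psi(a\cdot w),
\]
which is independent of $x$. So the product of any two of the forms $\Delta_x$ is
a square, and they are proportional. Generic $F$-points are Zariski dense in $V$,
so the lemma follows.
\end{proof}

The next proof follows the classical treatment of symmetric determinantal
representations by means of their kernel vectors.

\begin{lemma}\label{rigid}
For generic $x\in K^n$ we have $H_x(\xi,\xi')=H(\theta\xi,\theta\xi')$, where
$\theta\in\mathrm{GL}_n(K)$ is algebraic over $F_0(x)$, and $H$ is a symmetric
bilinear map over $F_0$ which has no zero divisors over $F$.
\end{lemma}

\begin{proof}
We may assume that $n>1$. As $\sum_{a\in\F_p^n}\Delta(a)^{p-1}=-1$, the monomial
$(a_1\cdots a_n)^{p-1}$ occurs in $\Delta^{p-1}$. So the cone
$\Sigma:=\{\Delta=0\}$ is $F$-pure modulo $p$ by Fedder's criterion \cite{Fe}, and
hence seminormal \cite{HR}. It is therefore seminormal in characteristic zero.
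This means that a function on its normalization which is constant on fibres is
regular on $\Sigma$.

Embed $\bar F_0$ in $\mathbb C$. Take a small contractible neighbourhood $U$ in
$V(\mathbb C)$ of a general point of $V(F_0)$, which we label $0$. For $t\in U$ let
$A_t(a)$ be the matrix $a\cdot H_t$, scaled so that $\det A_t=\Delta$. On the smooth
locus of $\Sigma$ the matrix $\adj A_t$ has rank one. So it equals $k_tk_t^T$ for a
vector $k_t(a)$ which is determined up to sign. Continuing $k_0$ along $U$ gives a
well-defined matrix $Z_t:=k_tk_0^T$. Any product of two of its entries is a
polynomial in $a$. So $Z_t$ is regular on the normalization of $\Sigma$, and it
is holomorphic in $t$. Its values at two points above the same $a\in\Sigma$ agree
up to a sign, which is independent of $t$. They vanish if $\adj A_0(a)=0$, and
otherwise they are equal and nonzero at $t=0$. Thus they agree, and $Z_t$ is
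given by forms of degree $n-1$.

Since $A_tZ_t$ and $Z_tA_0$ vanish on $\Sigma$, they equal $\Delta M$ and
$\Delta M'$ for constant matrices $M,M'$, which are near the identity when $t$ is
near $0$. So $MA_0=A_tM'$. Hence $M^{-1}A_tM^{-T}=A_0E$ for a constant matrix $E$
near the identity. Symmetry gives $A_0E=E^TA_0$, so
$A_0E=(E^{1/2})^TA_0E^{1/2}$. Thus $H_t$ is congruent to $H_0$ on a Zariski dense
set, and therefore $H_x$ is congruent to $H_0$ over $\bar K$.

A bilinear map whose determinant form is a nonzero multiple of $\Delta$ has no
zero divisors over $F$. So $H_0(Mu,u)=0$ for all $u$ implies $M=0$, and the group
of self-congruences of $H_0$ is finite. Hence a congruence between $H_x$ and
$H_0$ is algebraic over $F_0(x)$, and it defines a Galois cocycle with values in
$\mathrm{GL}_n(\bar F_0)$. As $K$ and $F_0$ have the same Galois group, Hilbert's
Theorem 90 provides an $F_0$-form $H$ of $H_0$ which is congruent to $H_x$ over
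$K$.
\end{proof}

\begin{lemma}\label{infinity}
Let $x=y/\tau$ with $y\in F^n$ generic, and let $H$ be as in Lemma~\ref{rigid}.
There is $\theta_0\in\mathrm{GL}_n(F_0)$ such that
$f(x)-H(\theta_0x,\theta_0x)$ has valuation greater than $-2$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lines} and \ref{unique}, $f(x)=f_2(y)\tau^{-2}+\cdots$, where $f_2$
is a nonzero algebraic function which is homogeneous of degree two. Let $\theta_0$
be the leading coefficient of $\theta$. Since $H$ has no zero divisors,
$\frac12f_2''=H(\theta_0\,\cdot\,,\theta_0\,\cdot\,)$. Put $Y:=\theta_0y$. Euler's
identity gives
\[
f_2=H(Y,Y)\quad\text{and}\quad df_2=2H(Y,\theta_0\,dy).
\]
So $Y\ne0$ and $H(Y,dY-\theta_0\,dy)=0$, whence $dY=\theta_0\,dy$.
Differentiating $f_2=H(Y,Y)$ twice now gives $H(Y,Y'')=0$. Thus $\theta_0$ is
constant, so its entries lie in $F_0$.

It remains to show that $\theta_0$ is invertible. Suppose that $\theta_0u=0$ with
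$0\ne u\in F_0^n$. Let $x_0,\xi\in F^n$ be jointly generic, and put
$\phi(c):=f\bigl(x_0+(u+c\tau^\epsilon\xi)/\tau\bigr)$ for a small rational
$\epsilon>0$. By Lemma~\ref{lines}, $\phi(0)=w\tau^{-2}+\cdots$ with $w\ne0$. For
$c\in F^*$ the argument of $f$ defines a valuation which is independent of $c$,
and which tends to the valuation defined by $y/\tau$ as $\epsilon\to0$. By
Lemma~\ref{unique}, for small $\epsilon$ the function
$f(x)-H(\theta_0x,\theta_0x)$ has valuation greater than $-2$ at this argument. As
$\theta_0u=0$, it follows that $v(\phi(c))>-2$. So $\phi[0,c_1,c_2]$ has leading
coefficient $w/(c_1c_2)$ for all distinct $c_1,c_2\in F^*$. This contradicts
\eqref{convex}.
\end{proof}

Lemma~\ref{infinity} concerns only the branch of $V$ at infinity which is visible
over $K$. To exclude other branches we return to Lemma~\ref{isolate}. Fix a
generic point $Q=(x_Q,f(x_Q))$ of $V(F)$, put $F_1:=F_0(Q)$ and $H_Q:=H_{x_Q}$,
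and let
\[
B=(B_1,\dots,B_n):=f(x)-f(x_Q)-f'(x_Q)(x-x_Q).
\]
The $B_i$ are restrictions to $V$ of polynomials of degree one on $\A^{2n}$.
Their leading forms at $Q$ are the components of $H_Q(\xi,\xi)$, where
$\xi=x-x_Q$. These components are algebraically independent.

\begin{lemma}\label{mult}
If a polynomial $\phi$ over $F_1$ of degree $k$ is not identically zero on $V$,
then $\ord_Q(\phi|_V)\le2k$.
\end{lemma}

\begin{proof}
Suppose that the leading form $\phi_0(\xi)$ has degree $l>2k$. Let $\mathfrak a$
be the ideal generated by the components of $H_Q(\xi,\xi)$. Choose $m$ so that
$d:=2m+l>nl$, and put $\mathfrak b:=\mathfrak a^m\phi_0$. This ideal is generated
in degree $d$, so its log canonical threshold $c$ satisfies $c\le n/d<1/l$. Hence
every log canonical centre of $\mathfrak b^c$ lies in the zero set of
$\mathfrak a$. There is a unique minimal centre through the origin \cite{K}. By
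uniqueness it is an absolutely irreducible cone defined over $F$. Since
$\mathfrak a$ has no nontrivial zero in $F^n$, this cone is the origin. On the
blow-up of the origin, the pair is locally the product of a pair on
$\mathbb P^{n-1}$ and a line whose origin has coefficient $cd-n+1$. So the
exceptional divisor can contain a log canonical centre only if $c=n/d$.

By the theorem of Hara and Yoshida \cite{HY}, the $F$-pure threshold of
$\mathfrak b$ modulo $p$ is therefore $n/d-o(1)$. If
$\mathfrak b^{\nu+1}\subset(\xi_1^p,\dots,\xi_n^p)$, then by the pigeonhole
principle that threshold is at most $(\nu+O(1))/p$. So some product of
$\nu=(n/d-o(1))p$ generators of $\mathfrak b$ is nonzero modulo
$(\xi_1^p,\dots,\xi_n^p)$. Multiplying it by a suitable monomial of degree $o(p)$
gives a nonzero multiple of $(\xi_1\cdots\xi_n)^{p-1}$.

In this product replace the leading forms by the $B_i$ and $\phi$ themselves.
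The result is unchanged modulo the $\xi_i^p$, and it is a polynomial of degree at
most
\[
\nu(m+k)+o(p)=\Bigl(\frac{m+k}{2m+l}\,n+o(1)\Bigr)p .
\]
As $Q$ is generic, the coefficients of the $B_i$ and of $\phi$ are values at $Q$
of fixed regular functions on a chart of $V$ with coordinates $x$, and the lower
bounds for the orders hold throughout this chart. So we obtain an identity as in
Lemma~\ref{isolate}, with $a$ nonzero at $Q\in D$. Since $(m+k)/(2m+l)<1/2$,
this is impossible.
\end{proof}

We can now finish the proof. Regard $F_1(V)$ as a function field in one variable
over $k:=F_1(B_2/B_1,\dots,B_n/B_1)$. Let $d$ be the degree of the rational
self-map of $\mathbb P^{n-1}$ defined by $H_Q(\xi,\xi)$. The valuation $\ord_Q$
is a place $\mathfrak q$ of this function field, of degree $d$. Let $\mathfrak h$
be the least common multiple of the polar divisors of the $2n$ coordinates.

The coordinates generate the field, so the polynomials of degree at most $j$ over
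$k$ span a space of dimension $j\deg\mathfrak h-O(1)$. Vanishing to order greater
than $2j$ at $\mathfrak q$ imposes at most $(2j+1)d$ conditions. If
$\deg\mathfrak h>2d$, then for large $j$ some nonzero element satisfies them.
Clearing denominators with a form of degree $m$ in the $B_i$ gives a polynomial
of degree at most $j+m$ and order greater than $2j+2m$. This contradicts
Lemma~\ref{mult}. Hence $\deg\mathfrak h\le2d$.

Now take $y$ generic over $F_1$ in Lemma~\ref{infinity}. The point $y/\tau$
defines a valuation of $F_1(V)$ for which $x$ has valuation $-1$, and $B$ has
leading term $H(\theta_0y,\theta_0y)\tau^{-2}$. The proof of Lemma~\ref{rigid}
shows that this quadratic map is congruent to $H_Q$ over $\bar F$. So the
valuation is trivial on $k$, and it is a place $\infty$ of degree at least $d$.
The pole of $B_1$ at $\infty$ therefore contributes at least $2d$ to
$\deg\mathfrak h$. It follows that $\mathfrak h$ is supported at $\infty$ alone,
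and that $B_1$ has divisor $2\mathfrak q-\mathfrak h$.

Consequently the components of
\[
\bigl(B-H_Q(x-x_Q,x-x_Q)\bigr)/B_1
\]
have no poles. They vanish at $\mathfrak q$, so they are zero. Thus $V$ is the
graph of a quadratic map. Since $D\subset V$, the functions in our sequence are
quadratic along the ultrafilter. So there is no sequence of counterexamples with
$p\to\infty$, and Theorem~\ref{main} is proved.

\section{Proof of Corollary~\ref{maincor}}

Let $f$ be planar. By Theorem~\ref{main}, the product
$x*y:=f(x+y)-f(x)-f(y)+f(0)$ is symmetric and bi-additive, and by planarity it
has no zero divisors. The affine lines of the plane of $f$ are the translates of
$D$ and of $N$. The bijection $(x,y)\mapsto(x,y-f(x))$ carries them to the lines
$y=a*x+b$ and $x=c$. So the plane is coordinatized by a commutative presemifield,
and hence by a commutative semifield \cite{CH}.

Next let $x^t$ be planar, where we may assume that $0<t<q$. The degree of $x^t$
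over $\F_p$ is the sum of the base-$p$ digits of $t$. This sum is at most two by
Theorem~\ref{main}, and it is not one because additive maps are not planar. So
$t=p^i+p^j$. Conversely, $x^{p^i+p^j}$ is planar unless $z^{p^i}=-z^{p^j}$ for
some $z\in\F_q^*$. Taking norms to $\F_p$ would then give $1=(-1)^n$, which is
false since $n$ is odd.

\end{document}
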